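\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{situation}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\setenumerate[1]{label=(\alph*)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\I}{\mathcal I}
\newcommand{\X}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
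\newcommand{\sN}{\mathsf N}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Eul}{Eul}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\LF}{LF}

\begin{document}

\title[Symmetric powers of Hida families]{$p$-adic $L$-functions with canonical motivic periods for all symmetric powers of a Hida family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

According to Fukaya and Kato \cite{FK}, the values of a $p$-adic $L$-function should be normalized by periods that come from comparison isomorphisms. F\"utterer \cite{Fu} showed that for a Hida family of elliptic cusp forms this normalization can be achieved for all members at once. He did so by identifying the quotient of the $p$-adic and the complex period with a quotient $\varpi_\pm$ of Kitagawa's error terms.

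In higher rank such a statement is much stronger than the existence of a $p$-adic $L$-function. There are constructions in families for $\GL_{N+1}\times\GL_N$, $\GL_{2N}$ and $\mathrm{Sp}_{2N}$ \cite{Ja,BDW,Li}, but their interpolation formulas contain, for each member, a period or error term belonging to the large group. For symmetric powers of forms of weight at least $5$, Chen \cite{Ch} has proved Deligne's conjecture. This leaves one undetermined algebraic number for each member of the family and says nothing about how these numbers vary. To our knowledge, two-variable functions normalized by periods of the modular form itself were available only up to the third power \cite{Ki,H1,HY}.

Here we treat every symmetric power of every non-CM Hida family. We construct a $p$-adic $L$-function in the weight and the cyclotomic variable that interpolates the critical values of $\Sym^n$, with the expected factors at $p$ and $\infty$ and with the period
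\[
(\varpi_+\varpi_-)^{m(m+1)/2}\quad(n=2m),\qquad
(\varpi_+\varpi_-)^{m(m+1)/2}\,\varpi_\pm^{m+1}\quad(n=2m+1).
\]
No other constant depending on the member occurs, and there is no hypothesis on the residual representation or the tame level. Whenever F\"utterer's theorem applies, this is the formula of Fukaya and Kato (Proposition~\ref{prop:FK}). The precise result is Theorem~\ref{thm:main}. It leaves out finitely many members of weight $2$ and does not control denominators; see Remark~\ref{rem:limits}.

We compare the given family with a CM family of the same determinant, whose symmetric powers are governed by Katz's measure. The comparison is an induction on cross-ratios of Rankin--Selberg values along the Clebsch--Gordan rule. For a single form this idea is Chen's, and it builds on Mahnkopf's use of Eisenstein classes on the smaller group \cite{Ma}. To carry it out in families we construct Rankin--Selberg modular symbols in which \emph{both} classes may be Eisenstein. A twist at an auxiliary prime makes the coefficient system acyclic on the part of the boundary that the cycle meets, and this regularization works for $p$-adic and complex coefficients simultaneously. For even powers we also need Asai modular symbols for $\GL_N$ over an imaginary quadratic field, and we prove that their archimedean factor is nonzero. The relation between Asai values and Whittaker periods goes back to \cite{GHL}, and the $p$-adic construction for $N=2$ to \cite{LW}. At $p$ we use the open orbit, as in \cite{LS}.

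\subsection*{Notations and conventions}

Let $p\ge5$ be a prime and fix a field isomorphism $\CC\cong\CC_p$. Unlike \cite{Fu}, we let uniformizers correspond to geometric Frobenii, so the cyclotomic character corresponds to $|\cdot|$. Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(t)=e^{2\pi it}$. For a character $\xi$ of $\Q_p^\times$ put $\gamma(s,\xi)=\epsilon(s,\xi,\psi_p)L(1-s,\xi^{-1})/L(s,\xi)$. In a general linear group, $\bar B$ is the lower triangular Borel subgroup and $\sN$ the upper triangular unipotent subgroup. ``Almost all'' means all but finitely many.

\section{Symmetric powers and their critical values}

\subsection{A Hida family and its CM companion}

Let $F$ be a new Hida family without complex multiplication. Its coefficient ring $\I$ is a normal domain finite over $\Z_p[[1+p\Z_p]]$; let $\cO$ be the integral closure of $\Z_p$ in it. We replace $\I$ by finite normal extensions whenever convenient. Let $V$ be the Galois representation of $F$ over $\Frac\I$ and $\delta=\det V$. For an arithmetic point $x\colon\I\to\bar\Q_p$ over $\cO$, of weight $k\ge2$, we put $w=k-1$ and denote the associated newform by $f_x$. Thus $L(V_x,s)=L(f_x,s)$. No $f_x$ has complex multiplication.

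Fix nonzero $\I$-adic modular symbols $\Xi^\pm$ in the $F$-eigenspace. Let $\cE_p^\pm(x)$ and $\cE_\infty^\pm(x)$ be Kitagawa's error terms, that is, the coordinates of $\Xi_x^\pm$ and of the complex modular symbol with respect to a common basis \cite[\S3.2.1]{Fu}. Put
\[ \varpi_\pm(x)=(2\pi i)^w\,\cE_p^\mp(x)/\cE_\infty^\mp(x). \]
Let $\X$ be the set of arithmetic points at which $\varpi_+\varpi_-\neq0$ and $f_x$ is in the principal series at $p$. It contains almost all arithmetic points. If the $\Xi^\pm$ are bases, as in \cite{Fu}, it contains all of those of weight at least $3$.

Fix an imaginary quadratic field $K$, of discriminant $d_K$ and with quadratic character $\omega$, in which $p=\mathfrak p\bar{\mathfrak p}$ splits. We write $\Ind$ for induction from $K$ to $\Q$.

\begin{lem}
There is a character $\mu\colon G_K\to\I^\times$, unramified at $\mathfrak p$, such that $V'=\Ind\mu$ has determinant $\delta$.
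\end{lem}
\begin{proof}
We must extend $\delta\omega$ from $\A^\times$ to $\A_K^\times/K^\times\CC^\times$. It is trivial on $\R^\times$. Let $U=\cO_{K,\mathfrak p}^\times U^p$, where $U^p$ is a small open subgroup of the units away from $p$. If $a\in K^\times\cap\A^\times U\CC^\times$, then $a/\bar a$ is a root of unity close to $1$, so $a\in\Q^\times$. Hence $\A^\times\cap K^\times U\CC^\times=\Q^\times\R^\times(U^p\cap\A^\times)$, and $\delta\omega$ is trivial on this group. So $\delta\omega$ extends to $\A^\times K^\times U\CC^\times$, trivially on the last three factors. This subgroup is open of finite index, and we extend further.
\end{proof}

Let $\bar\mu$ be the conjugate of $\mu$, so that $\mu\bar\mu=\delta|_K$. For $e\in\{0,1\}$ and integers $a\le b$ define
\[ S_n=\Sym^nV\otimes\delta^{-\lfloor n/2\rfloor},\qquad
B^e_{a,b}=\Sym^{b-a}V|_K\otimes\mu^{e-b}\bar\mu^{a}. \]
A representation $A$ is \emph{admissible of parity $e$} if it is a direct sum of twists, by finite order characters of $G_\Q$, of representations $S_n$ with $n\equiv e\bmod 2$, or $B^e_{a,b}$, or $\Ind B^e_{a,b}$. Then $A_x$ is pure of weight $ew$. We write $A'$ for the representation obtained on replacing $V$ by $V'$.

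At a place above $p$, the semisimplification of $A$ is a sum of characters $\xi\colon\Q_p^\times\to\I^\times$. We say that $\xi$ has \emph{slot} $a$ if $\xi\delta^{-a}$ has finite order on inertia. We denote by $\xi_x$ the smooth character attached to its specialization; $\xi_x(p)$ has valuation $aw$. The slots of $B^e_{a,b}$ at $\mathfrak p$ are $a,\dots,b$.

We will use the following identities, where $a<b$ and $m\ge1$ in the last line:
\begin{equation}\label{eq:CG}
\begin{gathered}
S_n|_K=B^e_{-\lfloor n/2\rfloor,\lceil n/2\rceil},\qquad
\Ind B^e_{a,b}=\Ind B^e_{e-b,e-a},\\
(B^e_{a,b})'=\bigoplus_{i=a}^bB^e_{i,i},\qquad
B^e_{a,b}\otimes B^{1-e}_{i,i}=B^1_{a+i,b+i},\\
S'_{2m}=\omega^m\oplus\bigoplus_{i=1}^m\Ind B^0_{i,i},\qquad
S'_{2m+1}=\bigoplus_{i=1}^{m+1}\Ind B^1_{i,i},\\
B^0_{a,b}\otimes B^1_{0,1}=B^1_{a,b+1}\oplus B^1_{a+1,b},\qquad
S_{2m}\otimes V=S_{2m+1}\oplus S_{2m-1}.
\end{gathered}
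\end{equation}

At a prime $v\ne p$ the local type is constant in a Hida family (see \cite[\S3.3]{Fu}). So the Frobenius-semisimple Weil--Deligne representation of $A_x$ at $v$ is a sum of fixed representations, twisted by specializations of unramified $\I^\times$-valued characters. In particular its conductor is constant, and its Euler factor and $\epsilon$-factor vary analytically.

\subsection{Critical values}

Let $\tilde\I$ be the completed base change of $\I$ to the maximal unramified extension of $\cO$. Put $\Lambda=\tilde\I[[\Z_p^\times]]$ and let $\cK$ be its total ring of fractions. Let $\Lambda_\X$ be the ring obtained from $\Lambda$ by inverting the elements of $\I$ that vanish nowhere on $\X$.

Let $\eta$ be a Dirichlet character of conductor prime to $p$. We consider triples $z=(x,\chi,j)$ with $x\in\X$, $\chi$ a Dirichlet character of $p$-power conductor and $j\in\Z$. Each of them is a point of $\operatorname{Spec}\Lambda$. We put
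\[ \vartheta=\eta\chi|\cdot|^j,\qquad \sgn z=\eta\chi(-1)(-1)^j. \]
The sign is constant on each component of $\operatorname{Spec}\Lambda$. Let $Z$ be the set of triples with $1\le j\le w$. For $z\in Z$ and admissible $A$ define
\begin{equation}\label{eq:L}
\begin{aligned}
\cL(A,z)&=\Big(L^{(p)}(A_x\otimes\vartheta,s)\prod_\xi\gamma(s,\xi_x\vartheta_p)^{-1}\Big)\Big|_{s=0},\\
\Gamma(A,z)&=\prod_\xi\frac{(j-a(\xi)w-1)!}{(2\pi i)^{j-a(\xi)w}}.
\end{aligned}
\end{equation}
Here $L^{(p)}$ is the $L$-function without its factors at $p$ and $\infty$, and $\xi$ runs through the characters of slot $a(\xi)\le0$ at all places above $p$. Both expressions are multiplicative in $A$ and invariant under induction. For a finite set $\Sigma\not\ni p$ of primes, let $\Eul_\Sigma(A)\in\Lambda$ interpolate the product of the inverse Euler factors at $\Sigma$. It is a product of terms $1-u[v]^{-1}$ with $u\in\I^\times$ and $v\in\Sigma$. By Weierstrass preparation its zero locus is finite over $\operatorname{Spec}\tilde\I$.

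For odd $n$, the set $Z$ is the set of critical points of $S_n$. For $n=2m$, the critical points are the $z\in Z$ with $\sgn z=(-1)^m$, together with the triples with $1-w\le j\le0$ and $\sgn z=-(-1)^m$. At the latter we define $\cL$ and $\Gamma$ by \eqref{eq:L}, using only the slots $a(\xi)<0$.

\begin{dfn}
A subset $\X^\circ\subseteq\X$ is \emph{large} if it contains all points of $\X$ of weight at least $3$ and almost all of weight $2$. Let $g_1,g_2$ be functions on $Z$, or on the part of $Z$ of one sign. We write $g_1\sim g_2$ if there are $u\in\cK$ and a large $\X^\circ$ with the following property: for every $x\in\X^\circ$ and almost all $z$ above $x$, the element $u$ is regular and nonzero at $z$, and $g_1(z)=u(z)g_2(z)$.
\end{dfn}

\begin{lem}\label{lem:sim}
Suppose that $\cM\in\Lambda_\X$ has the values $g(z)\Eul_\Sigma(A,z)\cL(A,z)$, where $g$ vanishes nowhere. Then $g\,\cL(A)\sim1$.
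\end{lem}
\begin{proof}
The $L$-function of $A_x$ is automorphic \cite{NT,AC}. If $k\ge3$ and $j=w$, we evaluate it on the edge of the critical strip or to the right of it, where it does not vanish. So $\cM(z)\neq0$ when $\chi$ is sufficiently ramified. Hence $\cM$ is nonzero on each component of each fibre of weight at least $3$, and therefore on each component of almost every fibre. On such a component it has finitely many zeros.
\end{proof}

\subsection{Known interpolation formulas}

\begin{thm}\label{thm:known}
For every $\eta$ the following hold.
\begin{enumerate}
\item \textup{(Kitagawa)} $\varpi_{\sgn z}\,\Gamma(V)\cL(V)\sim1$.
\item \textup{(Katz)} There is $\Omega\in\CC^\times$, depending only on $K$ and $\mathfrak p$, such that
\[ \Omega^{|2a-e|w}\,\Gamma(B^e_{a,a})\cL(B^e_{a,a})\sim1\qquad(2a\neq e). \]
\item \textup{(Kubota--Leopoldt)} On the points of $Z$ of sign $+$, the function $\Gamma(S_0)\cL(S_0)$ is given by an element of $\cK$ that is regular at all of them.
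\end{enumerate}
\end{thm}
\begin{proof}
For (a) see \cite[Thm.~1.1]{Ki}, with the sign corrected as in \cite[\S3.3]{Fu}. For (b) see \cite{Ka} and, for arbitrary tame conductor, \cite[Thm.~II]{HT}; up to an elementary constant, $\Omega$ is the quotient of the $p$-adic and the complex CM period.\footnote{For a character of type $(-r,r')$, the different conventions for Gauss sums and for $\sqrt{d_K}$ change Katz's formula by a unit and a factor $c_1^rc_2^{r'}$. In our normalization $c_1=c_2$, since the dependence on $j$ must agree with the formula in (a) for a CM form. This factor is absorbed in $\Omega$.} In both cases apply Lemma~\ref{lem:sim}. In (c), the functional equation identifies the value with $\frac12L^{(p)}(\vartheta^{-1},1)$ times the $\epsilon$-factors away from $p$ and $\infty$.
\end{proof}

\subsection{Automorphic realizations}

\begin{dfn}
Let $E\in\{\Q,K\}$. A \emph{regular family of rank $N$} over $E$ is an admissible representation $\rho$ of $G_E$ of parity $e\equiv N-1$ whose characters $\xi_1,\dots,\xi_N$ at each place above $p$ have the slots $a_i=i-\lceil N/2\rceil$.
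\end{dfn}

Put $G_N=\operatorname{Res}_{E/\Q}\GL_N$. By \cite{NT,AC} there is an isobaric automorphic representation $\pi_x=\pi(\rho_x)$ of $G_N(\A)$ that corresponds to $\rho_x$ at all places, normalized by $L(s,\pi_x)=L(\rho_x,s+\frac{N-1}2)$. It is essentially tempered everywhere. It is cuspidal if $\rho=S_{N-1}$ or $S_{N-1}|_K$.

Let $\theta$ be the $\I^\times$-valued character of $\bar B(\Q_p)$ whose $i$-th component is $\xi_i$ times the $(i-1)$-th power of the cyclotomic character. It specializes to the product of a smooth character $\theta_x$ and the dominant weight
\begin{equation}\label{eq:lambda}
\lambda=(i-1-a_iw)_{1\le i\le N}\qquad\text{(at each embedding of $E$)}.
\end{equation}
Let $I(\theta_x)$ and $\cV_\lambda$ be the smooth and the algebraic representation induced from $\bar B$, without normalization. Then $\pi_{x,p}=I(\theta_x)$, and $\pi_{x,\infty}$ has cohomology with coefficients in $\cV_\lambda^\vee$. Its infinitesimal character is regular, so the cuspidal summands of $\pi_x$ are pairwise distinct. The archimedean components attached to $\rho$ and to $\rho'$ are isomorphic.

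\section{Modular symbols for regular families}

\subsection{Eigenclasses and error terms}

Let $\rho$ be a regular family of rank $N$ and $G=G_N$. Let $K_\infty$ be the product of $\R_{>0}$ with $\mathrm{SO}(N)$ or $\mathrm U(N)$, and $X=G(\Q)\backslash G(\A)/UK_\infty$. Put $q_N=\lfloor N^2/4\rfloor$ if $E=\Q$ and $q_N=N(N-1)/2$ if $E=K$. If $E=\Q$ and $N$ is even, we fix a sign and work throughout in the corresponding eigenspace of $\pi_0(G(\R))$. Then $H^q(\mathfrak g,K_\infty;\pi_{x,\infty}\otimes\cV_\lambda^\vee)$ is zero for $q<q_N$ and a line for $q=q_N$.

Whittaker models over $K$ are taken with respect to $t\mapsto\psi(\operatorname{Tr}(t/\sqrt{d_K}))$. This character is unramified everywhere and trivial on $\A$. We realize $\pi_x$ by Eisenstein series on the unitary axis. Their Whittaker coefficient is nonzero because the cuspidal summands are distinct \cite[Ch.~7]{Sh}.

\begin{prop}\label{prop:franke}
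In $\varinjlim_UH^q(X,\cV_\lambda^\vee)$, the generalized eigenspace of $\pi_x$ for almost all spherical Hecke operators is zero if $q<q_N$. For $q=q_N$ it is one copy of the finite part of $\pi_x$, represented by forms in $\pi_x$. If $\pi_x$ is cuspidal, the same holds with compact supports.
\end{prop}
\begin{proof}
By \cite[Thm.~18]{Fr} the cohomology is computed by automorphic forms. By \cite{JS} the eigenspace comes from the forms with the cuspidal support $(P,\bigotimes\pi_i)$ of $\pi_x$. The $\pi_i$ are distinct and have the same exponent. So by the classification of the residual spectrum \cite{MW1}, Franke's filtration \cite[Thm.~14]{Fr} has one step, and this space of forms is induced from $\bigotimes\pi_i\otimes\Sym(\check{\mathfrak a}_P^G)$. By \cite[III.3.3]{BW}, its cohomology is obtained from that of $\pi_x$ on replacing the factor $H^*(\mathfrak a_P^G,\CC)$ by $H^*(\mathfrak a_P^G,\Sym(\check{\mathfrak a}_P^G))$, which is $\CC$ in degree $0$. This proves the first two claims. In the cuspidal case the eigenspace lies in the image of compactly supported cohomology, and the dimensions agree by Poincar\'e duality.
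\end{proof}

Away from $p$, let $U$ be the level of the new vectors of $\pi_x$, which does not depend on $x$. At $p$, take the group $J$ of matrices that are lower triangular modulo $p$. If $U$ is not neat, we take invariants in the cohomology of a neat normal subgroup.

Let $\cC$ be the space of continuous $f\colon\bar B(\Q_p)J\to\I$ with $f(bg)=\theta(b)f(g)$, and let $\cD$ be the dual module of measures. With $t=\operatorname{diag}(1,p,\dots,p^{N-1})$, right translation by $JtJ$ followed by restriction acts on $\cC$. This defines $U_p=[Jt^{-1}J]$ on $H^q(X,\cD)$. For large $r$ let $\cC_x^r\subseteq I(\theta_x)$ consist of the functions supported in $\bar B(\Q_p)J$ and fixed by the principal congruence subgroup of level $p^r$. Multiplying them by elements of $\cV_\lambda$ gives a map $\cD\to\cD_x^r=\Hom(\cC_x^r,\cV_\lambda^\vee)$. Write $\mathfrak P_x=\ker x$.

\begin{thm}[Hida]\label{thm:hida}
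The modules $M^q=H^q(X,\cD)^{\mathrm{ord}}$ are finitely generated over $\I$. Their localizations $M^q_x$ at $\mathfrak P_x$ fit, after extension of scalars, into Hecke equivariant exact sequences
\[ 0\to M_x^q/\mathfrak P_x\to H^q(X,\cD_x^r)^{\mathrm{ord}}\to M_x^{q+1}[\mathfrak P_x]\to0, \]
compatibly in $r$. The same holds with compact supports.
\end{thm}
\begin{proof}
See \cite{H2} and \cite[\S6]{KT}. We recall the reason, which does not depend on the support condition. On an integral model, $U_p$ is topologically nilpotent on the kernel of $\cD/\mathfrak P_x\to\cD_x^r$, so the two have the same ordinary cohomology after extension of scalars. The rest follows from the flatness of $\cD$, the compact Nakayama lemma and the long exact sequence for a uniformizer at $\mathfrak P_x$.
\end{proof}

\begin{prop}\label{prop:class}
There is a class $\Phi_\rho\in M^{q_N}$ with the Hecke eigenvalues of $\rho$ whose specialization at every $x\in\X$ is nonzero. If the $\pi_x$ are cuspidal, we can take it to be the image of such a class with compact support.
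\end{prop}
\begin{proof}
We claim that the ordinary part of $\Hom_J(\cC_x^r,\pi_{x,p})$ is the line spanned by the inclusion. The inclusion is fixed by $U_p$, because the translates of $\bar BJ$ that occur in $U_p$ partition $\bar BJ$. The other nonzero eigenvalues are read off from the Jacquet module. They belong to permutations $\varsigma\neq1$ and have valuation $\pm w\sum_i(i-1)(a_{\varsigma(i)}-a_i)\neq0$. This proves the claim. By Proposition~\ref{prop:franke}, the generalized eigenspace of $\pi_x$ in $H^q(X,\cD_x^r)^{\mathrm{ord}}$ is therefore zero for $q<q_N$ and a line for $q=q_N$.

Let $\mathfrak q$ be the prime of the spherical Hecke algebra over $\I$ defined by $\rho$, and $\mathfrak m_x=\mathfrak q+\mathfrak P_x$. For almost all $x$ we have $M_x^{q_N+1}[\mathfrak P_x]=0$, so $\mathfrak m_x$ lies in the support of $M^{q_N}$. Hence so does $\mathfrak q$.

Now take any $x\in\X$ and complete $M^{q_N}$ at $\mathfrak m_x$. The result is nonzero. It is torsion-free by the exact sequence in degree $q_N-1$, and cyclic by the one in degree $q_N$. So it is free of rank one over the completion of $\I$ at $\mathfrak P_x$, and it is killed by $\mathfrak q$. It is a direct summand of the completion of $M^{q_N}$ at $\mathfrak P_x$. Thus specialization at $x$ is nonzero on $M^{q_N}[\mathfrak q]$. Its kernel is closed and nowhere dense in this compact module. As $\X$ is countable, Baire's theorem provides $\Phi_\rho$. The argument with compact supports is the same.
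\end{proof}

For each isomorphism class of $\pi_{x,\infty}$, and each sign, fix a cocycle $W_\infty$ with values in the Whittaker model that spans $H^{q_N}(\mathfrak g,K_\infty;\pi_{x,\infty}\otimes\cV_\lambda^\vee)$. For $f\in I(\theta_x)$ let $W_f$ be its Jacquet integral. Let $W^{\mathrm{new}}$ be the new vector away from $p$, with $W^{\mathrm{new}}(1)=1$.

\begin{dfn}
The \emph{error term} $\cE(\rho,x)\in\CC^\times$ is defined by
\[ \Phi_{\rho,x}(f)=\cE(\rho,x)\,[W_\infty\otimes W_f\otimes W^{\mathrm{new}}]\qquad(f\in\cC_x^r). \]
\end{dfn}

\subsection{Two cycles and their open orbits}

\begin{situation}\label{sit}
We treat two cases in parallel.
\begin{itemize}
\item[(R)] The families $\rho,\sigma$ are regular over $E$, of ranks $N+1$ and $N$. Put $G=G_{N+1}$, $H=G_N$, $A=\rho\otimes\sigma$ and $\Theta=\vartheta|\cdot|^{-N}$, composed with the norm if $E=K$. Let $Y$ be the locally symmetric space of $H$, formed without dividing by $\R_{>0}$. Its dimension is $q_{N+1}+q_N$.
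\item[(A)] The family $\rho$ is $S_m|_K$ or $S'_m|_K$, of rank $N=m+1\ge2$ and parity $e$. Put $G=\operatorname{Res}_{K/\Q}\GL_N$, $H=\GL_{N/\Q}$, $A=\As(\rho)\otimes\delta^{-e}$ and $\Theta=\vartheta^{-1}\delta^{-e}|\cdot|^{2-N}$. Let $Y$ be the locally symmetric space of $H$, of dimension $q_N+N-1$. We only consider $z$ with $\sgn z=(-1)^m$.
\end{itemize}
From now on $X$ is the space attached to $G$. In case (A) the representation $A$ is $A_m$ or $A_m'$, where
\begin{equation}\label{eq:Am}
A_m=\bigoplus_{i=0}^mS_{2i}\otimes\omega^{m-i}=S_{2m}\oplus(A_{m-1}\otimes\omega).
\end{equation}
\end{situation}

Let $\mathcal Y$ be the product of the flag variety of $G$ with the flag variety of $H$ in case (R), and with the space of row vectors in case (A). Let $v$ be a prime that splits in $K$. Over $\Z_v$, the group $H$ has an open orbit on $\mathcal Y$ with trivial stabilizer. We use the integral base point $y=(y_1,y_2)$ of \cite[\S1.3]{LLSS}; in case (A), $y_2=(0,\dots,0,1)$. Write $H_v^1$ and $G_v^1$ for the principal congruence subgroups of level $v$. Then $H_v^1$ acts simply transitively on the residue disc of $y$.

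If the local components at $v$ are principal series, we define a vector $f_v$ in $\pi(\rho_x)_v\otimes\pi(\sigma_x)_v$, respectively in $\pi(\rho_x)_v\otimes\mathcal S(\Q_v^N)$. It is the section supported on this residue disc with
\begin{equation}\label{eq:f}
f_v(yh)=\Theta_v(\det h)^{-1}\qquad(h\in H_v^1).
\end{equation}

\begin{thm}[Li--Liu--Su--Sun]\label{thm:LLSS}
Consider principal series of $\GL_M(\Q_v)$ and $\GL_N(\Q_v)$, $M\in\{N,N+1\}$, obtained by normalized induction of $(\nu_i)$ and $(\nu'_{i'})$ from $\bar B$. If $M=N$, include a Schwartz function in the datum $f$. Let $Z(s,f)$ be the Rankin--Selberg integral of the Jacquet integrals of $f$. For suitable Haar measures and $f$ supported in the open orbit,
\[ \int f(yh)|\det h|^{s-\frac{M-N}2}dh
=Z(s,f)\prod_{\substack{i+i'\le M\\ i'<i}}\nu_i\nu'_{i'}(-1)\prod_{i+i'\le M}\gamma(s,\nu_i\nu'_{i'}). \]
\end{thm}
\begin{proof}
This is the main theorem of \cite{LLSS} on a nonempty open set of unramified twists. For our $f$ both sides are rational in the twisting parameters.
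\end{proof}

In case (A) the role of $\Phi_\sigma$ is played by an Eisenstein class. Let $\Pol^d$ be the space of homogeneous polynomials of degree $d$ on row vectors $t$. For a column vector $u\ne0$, send a point of the symmetric space of $H$, viewed as a Euclidean metric up to scaling, to the shortest vector on the hyperplane $tu=1$. Pulling back the forms
\[ P(t)\sum_i(-1)^it_i\,dt_1\wedge\dots\wedge\widehat{dt_i}\wedge\dots\wedge dt_N\qquad(P\in\Pol^d) \]
gives an $(N-1)$-form $\beta_u^d$ with values in $(\Pol^d)^\vee$. For $\phi\in\mathcal S(\A_f^N)$ with $\phi(0)=0$ and $h\in H(\A_f)$, put
\[ E^d(\phi)(h)=\sum_{u\in\Q^N\smallsetminus0}\widehat{h\phi}(u)\,\beta_u^d. \]
The sum converges for $d>0$ and is defined by Hecke summation for $d=0$. It is a closed form of moderate growth on $Y$, whose coefficients are mirabolic Eisenstein series.

\begin{thm}[Nori, Beilinson--Kings--Levin]\label{thm:eis}
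Let $\phi^p=\bigotimes_{v\ne p}\phi_v$ have algebraic values, and assume that $\hat\phi_v(0)=0$ for some $v$. There is a class
\[ \mathrm{Eis}\in H^{N-1}\big(Y,\operatorname{Meas}(\Z_p^N\smallsetminus p\Z_p^N,\Z_p)\big)\otimes\bar\Q_p \]
whose value on the functions $\phi_pP$, with $\phi_p$ locally constant and $P\in\Pol^d$, is represented by $C_dE^d(\phi^p\phi_p)$. The constant $C_d\ne0$ depends only on $N$ and $d$.
\end{thm}
\begin{proof}
View $\phi^p$ as a function of degree zero on the prime-to-$p$ torsion of the universal real torus over $Y$. Pull back the associated topological polylogarithm of \cite{BKL} to the nonzero $p$-torsion points. The stalks of the logarithm sheaf are the spaces of measures, and the moments of the class are the Eisenstein classes of \cite{No}. For the series see \cite{No,BKL}, and for the Hecke summation \cite{BCG}.
\end{proof}

\subsection{Regularization at an auxiliary prime}

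\begin{dfn}
The character $\eta$ is \emph{generic} if there is an odd prime $\ell\neq p$, split in $K$, at which $V$ and $\mu$ are unramified and $\eta$ has conductor $\ell^2$.
\end{dfn}

In this section $\eta$ is generic and $\rho,\sigma$ are unramified at $\ell$. Call a maximal parabolic subgroup $P\subset G$ \emph{relevant} if it contains the diagonal torus of $G$ and the upper triangular subgroup of $H$. Let $\sN_P$ be its unipotent radical. The next lemma is an instance of stability in the sense of \cite{NV}.

\begin{lem}\label{lem:stable}
We have $f_\ell=f_1\otimes f_2$, where $G^1_\ell$ acts on $f_1$ by a character $\tau$ that does not depend on $z$. For all relevant $P$ and all $h\in H(\Q_\ell)$, the character $\tau$ is nontrivial on $G_\ell^1\cap h^{-1}\sN_P(\Q_\ell)h$.
\end{lem}
\begin{proof}
Modulo $\ell^2$, the residue disc is the tangent space $T_y\mathcal Y(\mathbb F_\ell)\cong\mathfrak h(\mathbb F_\ell)$. On it, $f_\ell$ is the additive character attached to $c\operatorname{tr}$ for some $c\neq0$. So it is a product of characters of the two factors of the tangent space. A cotangent vector of a flag variety is a nilpotent matrix, and the congruence subgroup acts on the corresponding section through the character that this matrix defines under the trace pairing. This gives $\tau$. By the Iwasawa decomposition we may assume $h\in H(\Z_\ell)$. If the last claim fails, the matrix $\tau$ lies in the Lie algebra of $P^h=h^{-1}Ph$ over $\mathbb F_\ell$.

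In case (R), at a place above $\ell$, the upper left $N\times N$ block of $\tau$ is $c-\tau_2$ with $\tau_2$ nilpotent. So this block is invertible. One diagonal block of the Levi quotient of $P^h$ lies in $H$. The image of $\tau$ in that block is both nilpotent and invertible, which is absurd.

In case (A), $\tau=(\tau_1,\tau_2)$ is a pair of nilpotent matrices and $c-\tau_1-\tau_2$ has rank at most $1$. If $\tau_1$ and $\tau_2$ preserve a proper nonzero subspace, then $c-\tau_1-\tau_2$ vanishes on this subspace or on the quotient. There $\tau_1=c-\tau_2$ is again both nilpotent and invertible.
\end{proof}

Let $\iota\colon Y\to X$ be the proper map $h\mapsto hy_1^{-1}$, with $y_1$ placed at $p$, at sufficiently small levels.

\begin{prop}\label{prop:reg}
Let $\mathcal F$ be $\cD$ or $\cD_x^r$. On the $\tau$-eigenspace of $G_\ell^1$ there are maps
\[ \iota^*_c\colon H^q(X,\mathcal F)[\tau]\to H^q_c(Y,\iota^*\mathcal F), \]
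compatible with specialization. If a class is represented by a closed form $\alpha$ whose coefficients are automorphic forms in the $\tau$-eigenspace, then $\iota^*\alpha$ is rapidly decreasing and represents its image. The constant terms of $\alpha$ along a relevant $P$ vanish on $P(\A)H(\A)$.
\end{prop}
\begin{proof}
We regard the eigenspace as the cohomology of $\mathcal F\otimes\tau^{-1}$ at level $G_\ell^1$. The faces of codimension one of the Borel--Serre compactification $\bar X$ come from pairs $(P,g)$, with $P$ maximal and $g\in G(\A_f)$. Call such a face good if $\tau$ is nontrivial on $G_\ell^1\cap g_\ell^{-1}\sN_P(\Q_\ell)g_\ell$. Let $\bar X^\circ$ be the complement of the closures of the faces that are not good.

Over the reductive Borel--Serre compactification, $\partial\bar X^\circ$ is properly fibred in nilmanifolds. Each belongs to a parabolic subgroup contained in a good one. The cohomology of a finitely generated nilpotent group with finite coefficients is that of its profinite completion. Here the $\ell$-part of the completion acts through a nontrivial character of $\ell$-power order, so the cohomology vanishes. Passing to limits and to lattices, we see that $\mathcal F\otimes\tau^{-1}$ is acyclic on the fibres, and hence on $\partial\bar X^\circ$. Therefore
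\begin{equation}\label{eq:rel}
H^q(\bar X^\circ,\partial\bar X^\circ;\mathcal F\otimes\tau^{-1})\xrightarrow{\ \sim\ }H^q(X,\mathcal F\otimes\tau^{-1}).
\end{equation}

A Siegel set of $H(\R)$ lies in a finite union of Siegel sets of $G(\R)$, taken for Borel subgroups that contain the diagonal torus and the upper triangular subgroup of $H$. In case (R) the Borel subgroup is determined by the position of the last diagonal entry $1$ among the others. All maximal parabolic subgroups containing these Borel subgroups are relevant. By Lemma~\ref{lem:stable}, the closure of $\iota(Y)$ in $\bar X$ thus lies in $\bar X^\circ$. So the left side of \eqref{eq:rel} pulls back to $H^q_c(Y)$. This defines $\iota_c^*$, naturally in $\mathcal F$.

If $(P,g)$ is good, the constant term $\alpha_P$ at a point of $P(\A)G(\R)g$ is invariant under an element of $G^1_\ell$ on which $\tau\neq1$. So it vanishes there, which gives the last claim. Near a point of $\partial\bar X^\circ$, the constant terms along all adjacent maximal parabolic subgroups vanish. Hence $\alpha$ and its derivatives are rapidly decreasing there \cite[\S I.2]{MW2}. Rapidly decreasing forms give a fine resolution of the extension by zero of a local system \cite[\S5]{Bo}. So $\alpha$ represents the preimage of its class under \eqref{eq:rel}, and we pull back by $\iota$.
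\end{proof}

\subsection{Interpolation}

If $E=\Q$ in case (R), one of $\rho,\sigma$ has even rank. For it we take the sign
\begin{equation}\label{eq:sign}
-\sgn z\cdot(\text{trace of complex conjugation on the family of odd rank}).
\end{equation}
This is the sign for which integration over $Y$ can be nonzero. Indeed, in odd rank $\pi_0$ is generated by the central element $-1$, which acts on the cohomology by this trace. The orientation character of $Y$ is $(-1)^{N+1}$, and the $p$-adic avatar of $\Theta$ has sign $(-1)^N\sgn z$.

\begin{thm}\label{thm:interp}
In Situation~\ref{sit}, assume that
\begin{enumerate}[label=(\roman*)]
\item $\eta$ is generic and $\rho,\sigma$ are unramified at $\ell$, or
\item the $\pi(\rho_x)$ are cuspidal.
\end{enumerate}
Let $\Sigma$ be the set of primes, other than $p$ and in case \textup{(i)} other than $\ell$, at which $K,V,\mu,\eta,\rho$ or $\sigma$ ramifies. Then there is $\cM\in\Lambda_\X$ such that for all $z\in Z$
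\begin{equation}\label{eq:interp}
\cM(z)=\kappa(z)\,\cE(\rho,x)\,\cE(\sigma,x)\Eul_\Sigma(A,z)\,\cL(A,z),
\end{equation}
where $\cE(\sigma,x)$ is omitted in case \textup{(A)}. The number $\kappa(z)$ is nonzero. It depends only on $k$, $j$, $\sgn z$ and the archimedean components, and it is the same under \textup{(i)} and \textup{(ii)}.

In case \textup{(R)} and for fixed $x$, the right side with $\Eul_\Sigma$ omitted is given by a bounded measure on $\Z_p^\times$.
\end{thm}
\begin{proof}
We prove everything except $\kappa\neq0$, which is Proposition~\ref{prop:arch}.

\emph{Test vectors at $\Sigma$.} Let $v\in\Sigma$ and $r\gg0$. Let $J_r\subset G(\Q_v)$ be the group of $g$ with $g_{ab}\equiv\delta_{ab}\bmod v^{r(1+2a-2b)}$. The Whittaker character of $J_r\cap\sN$ extends to a character of $J_r$ that is trivial on $J_r\cap\bar B$. Averaging the new vector over $J_r\cap\sN$ against this character gives an eigenvector $W$ of $J_r$ with $W(1)=1$, a Howe vector.

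The restriction of $W$ to the mirabolic subgroup is supported in $\sN(J_r\cap\bar B)$. To see this, let $g$ lie in the upper left $\GL_a$ and suppose $W(g)\neq0$. Compare right and left translation by the elements of $J_r\cap\sN$ that are supported in column $a+1$. This shows that the last row of $g$ is that of an element $b\in J_r\cap\bar B\cap\GL_a$. Then $gb^{-1}\in\sN\cdot\GL_{a-1}$, and we continue by induction.

In case (R) we pair $W$ with the new vector of $\sigma$. The local integral is then a positive constant. In case (A), let $g\mapsto g^*=w_0\,{}^tg^{-1}w_0$, with $w_0$ antidiagonal. This involution preserves $J_r$, $\sN$, $\bar B$ and $H$, so $W^*(g)=W(g^*)$ is again a Howe vector. Use $w_0$ to view $\hat\phi_v$ as a function on row vectors, and choose it to be the characteristic function of $y_2(J_r\cap\bar B\cap H)$. Then $\hat\phi_v(0)=0$, and Flicker's local integral of $(W^*,\hat\phi_v)$ is a positive constant. Note that $\Sigma\neq\emptyset$, because $K$ ramifies somewhere. At unramified primes we take the characteristic function of $\Z_v^N$.

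\emph{Test vectors at $\ell$.} In case (i) we use $f_\ell=f_1\otimes f_2$. The unramified principal series at $\ell$ is defined over $\I$, and all its specializations are irreducible. Consider the $u\in\I$ for which $uf_1$ is an $\I$-linear combination of translates of the spherical vector. By Nakayama's lemma they form an ideal that lies in no $\mathfrak P_x$. By Baire's theorem one of them vanishes nowhere on $\X$. The Jacquet integral of the spherical vector is the Casselman--Shalika product, which also vanishes nowhere on $\X$. The same applies to $f_2$ in case (R). In case (A) we put $\phi_\ell=f_2$.

Thus all test vectors are obtained from new vectors by Hecke operators with coefficients in $\Lambda_\X$. Apply these operators to $\Phi_\rho$ and $\Phi_\sigma$, and call the results $\Phi_1$ and $\Phi_2$. In case (A) let $\Phi_2=\mathrm{Eis}$.

\emph{Definition of $\cM$.} Let $\boldsymbol\Theta$ be the $\Lambda^\times$-valued idele class character that interpolates $\Theta$. Define a continuous $\Lambda$-valued section $\mathbf f_p$ by \eqref{eq:f}, with $\boldsymbol\Theta$ and the $\I^\times$-valued characters $\theta$ in place of the smooth ones. After translation of the flag components by $y$, it is supported in the cells $\bar BJ$. So it can be integrated against the coefficients of $\Phi_1$ and $\Phi_2$, and this functional is equivariant under $H_p^1$. Pull back $\Phi_2$ to $Y$, through $h\mapsto hy_2^{-1}$ in case (R), and put
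\[ \cM=\int_Y(\iota_c^*\Phi_1\cup\Phi_2)(\mathbf f_p)\cdot\boldsymbol\Theta\circ\det. \]
In case (i), $\iota_c^*$ is the map of Proposition~\ref{prop:reg}. In case (ii) it is the pullback of the compactly supported class.

\emph{Specialization.} At $z$, the section $\mathbf f_p$ becomes $f_p$ times the algebraic $H$-eigensection on the open orbit with value $1$ at $y$. We check that this section is regular on $\mathcal Y$. In case (R), let $\lambda$ and $\lambda'$ be the weights of $\rho$ and $\sigma$. By \eqref{eq:lambda},
\[ \lambda_i+\lambda'_{N+1-i}=N-1,\qquad\lambda_{i+1}+\lambda'_{N+1-i}=N-w. \]
So by the branching law, $\cV_\lambda\otimes\cV_{\lambda'}\otimes\det^{j-N}$ has an $H$-invariant vector exactly when $1\le j\le w$. In case (A) we have $\lambda_i+\lambda_{N+1-i}=N-1-ew$. The required vector in $\cV_\lambda\otimes\Pol^d$, with $d=N(j-1)$, exists if the representation of $\GL_N$ of highest weight $(\lambda_i+j-1)_i$ occurs in the product of the one of highest weight $\lambda$ with $\Pol^d$. By Pieri's rule this again means $1\le j\le w$.

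Hence $\cM(z)$ depends only on the classical specializations of the two classes. By Proposition~\ref{prop:reg} and Stokes' theorem, it is the integral over $Y$ of a rapidly decreasing form against a form of moderate growth.

\emph{Unfolding.} Insert a complex variable $s$. The integral is the one of \cite{JPSS} in case (R). In case (A) it is the one of \cite{Fl}, for the contragredient and for $\hat\phi$. These unfoldings use cuspidality only through the vanishing of the constant terms of the first form, along standard maximal $P$, on $\sN(\A)H(\A)$. In case (i) this vanishing holds by Proposition~\ref{prop:reg}. We obtain $\cE(\rho,x)\cE(\sigma,x)$ times a product of local integrals. The unramified primes contribute the partial $L$-function of $A_x\otimes\vartheta$. In case (A) this uses that $A$ is self-dual.

At $p$ we apply Theorem~\ref{thm:LLSS}, whose left side is the volume of $H_p^1$. In case (R), the condition $i+i'\le N+1$ says that the slot of $\xi_i\xi'_{i'}$ is at most $0$. This gives the $\gamma$-factors in \eqref{eq:L}. In case (A), the character of $A$ indexed by $(i,i')$ has slot $i+i'-N-1$. By the local functional equation \cite{JPSS}, the integral on the dual side is $\prod\gamma(1-s,\xi_x\vartheta_p^{-1})$ over the slots $\ge0$. By self-duality this is again the product in \eqref{eq:L}, up to signs.

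These signs, and the change of additive character when $E=K$, are products of values $\xi_x\vartheta_p(u)$, or of values of the inducing characters, at fixed $u\in\Z_p^\times$. So is the factor that comes from passing to the $\psi^{-1}$-Whittaker model of $\sigma$ by $\operatorname{diag}(\dots,1,-1,1)$. Each such value is a unit of $\Lambda$ times a power of $u$ that depends only on $k$ and $j$.

At $\ell$ the same calculation applies. There all characters have conductor $\ell^2$, so the $L$-factor is $1$ and the $\gamma$-factors are units of $\Lambda_\X$. The archimedean integral is holomorphic at $s=0$: in case (R) because the point is critical, and in case (A) because the integral converges. Let $\kappa(z)$ be its value, multiplied by the above powers of $u$. After dividing $\cM$ by a unit we get \eqref{eq:interp}.

For fixed $x$ we may use arbitrary test vectors at $\Sigma$. In case (R) a finite sum of local integrals equals the local $L$-factor, identically in $s$ \cite{JPSS}. This gives the last assertion.
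\end{proof}

\subsection{The archimedean factor}

\begin{prop}\label{prop:arch}
In both cases $\kappa(z)\ne0$.
\end{prop}
\begin{proof}
In case (R) this is Sun's theorem \cite{S1}: for essentially tempered cohomological representations with compatible weights and signs, the Rankin--Selberg functional is nonzero on the cohomology of bottom degree.

In case (A) it suffices to treat $k=2$ and $j=1$. Indeed, \eqref{eq:interp} then shows that $\cM$ is nonzero on each component of sign $(-1)^m$. The points with any given $(k,j)$ are Zariski dense in such a component, so $\kappa$ cannot vanish for them.

So let $k=2$ and $j=1$. After a twist, $\pi_{x,\infty}$ is the tempered representation $\Pi_N$ of $\GL_N(\CC)$ that has cohomology with trivial coefficients. Put $G'=\GL_{N-1}(\CC)$, $H'=\GL_{N-1}(\R)$, $K'=\mathrm U(N-1)$ and $q=q_N$. Restrict the cocycle $W_\infty^*$ to $G'$. We obtain a $(\mathfrak g',K')$-cocycle $W$ of degree $q$, with values in the Harish-Chandra Schwartz space of Whittaker functions on $G'$. The form $\beta_u^0$ is the invariant volume form on the unipotent radical of the stabilizer of $u$. Hence, up to a nonzero constant,
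\[ \kappa=\int_{\sN(\R)\backslash H'}W(\mathbf v)(h)\,\sgn(\det h)^N\,dh, \]
where $\mathbf v$ spans $\bigwedge^q(\mathfrak h'/\mathfrak{so}(N-1))$.

Beuzart-Plessis \cite[\S1.1 and \S3]{BP} has given the spectral expansion of this integral. After a twist by $(\det/|\det|)^N$ it reads
\begin{equation}\label{eq:BP}
\kappa=\int\beta_\Pi\big(W_\Pi(\mathbf v)\big)\,d\mathbf m(\Pi).
\end{equation}
Here $\Pi$ runs through the stable base changes of the tempered packets of the quasi-split unitary group in $N-1$ variables. The measure $\mathbf m$ is a multiple of the Plancherel measure of that group, and $\beta_\Pi$ is a nonzero $(H',\sgn^N)$-equivariant functional on $\Pi$. The $G'$-map $W\mapsto W_\Pi\in\Pi$ is defined by pairing $W$ with the Whittaker functions of $\Pi$. The formula is proved there for Schwartz functions. It extends to our $W$ by density, since the uniform estimates for tempered Whittaker functions \cite[\S2.14]{BP} make both sides continuous in the Harish-Chandra topology.

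Each $W_\Pi$ is a cocycle. As $\mathbf v$ has top degree for $H'$, the number $\beta_\Pi(W_\Pi(\mathbf v))$ depends only on the class of $W_\Pi$ in $H^q(\mathfrak g',K';\Pi)$. This group vanishes for every tempered $\Pi$ other than $\Pi_{N-1}$. Moreover $\Pi_{N-1}$ is the base change of a discrete series, so it is an atom of $\mathbf m$. Thus \eqref{eq:BP} reduces to a positive multiple of its term at $\Pi_{N-1}$.

The class of $W_{\Pi_{N-1}}$ is nonzero, because its pairing with the bottom degree class of $\Pi_{N-1}^\vee$ is the Rankin--Selberg symbol of $\Pi_N\times\Pi_{N-1}$, which is nonzero by \cite{S1}. It therefore spans $H^q(\mathfrak g',K';\Pi_{N-1})$, the line of top degree. By \cite{S2}, the $(H',\sgn^N)$-equivariant functional on $\Pi_{N-1}$, which is unique up to a scalar, is nonzero on this line. Hence $\kappa\neq0$.
\end{proof}

\section{Period relations and $p$-adic $L$-functions}

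\subsection{The predicted values}

Define
\[
\Per_{2m}(z)=(\varpi_+\varpi_-)^{m(m+1)/2},\qquad
\Per_{2m+1}(z)=(\varpi_+\varpi_-)^{m(m+1)/2}\,\varpi_{(-1)^m\sgn z}^{m+1}.
\]
This section explains these monomials. It is not used in the proof of Theorem~\ref{thm:main}.

For a critical motive $M$ with Dabrowski--Panchishkin subspace $M^{\mathrm{DP}}$, the value predicted by Fukaya and Kato is a product of factorials with
\[ \LF_p(M)\,L(M,0)\,\Omega_p(M)/\Omega_\infty(M); \]
see \cite[\S3.1]{Fu} for the definitions. The period $\Omega_p(M)$ contains the factor $\epsilon(M^{\mathrm{DP}})^{-1}$, and it depends on an isomorphism $\beta$ between $M^+$ and $M^{\mathrm{DP}}$. We form the $\epsilon$-factor with $\psi_p$. This is the change of additive character, suggested by Zaehringer, that removes the factor $\chi_p(-1)$ found in \cite{Fu}. For $M=S_{n,x}\otimes\vartheta$ the definitions give
\begin{equation}\label{eq:LF}
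\cL(S_n,z)=\epsilon(M^{\mathrm{DP}})^{-1}\LF_p(M)\,L(M,0).
\end{equation}

\begin{prop}\label{prop:FK}
Assume the hypotheses of the main theorem of \cite{Fu}, with $\Xi^\pm$ the bases chosen there. Take for $\beta$ the isomorphism that matches the monomial bases. Then the value predicted for $S_{n,x}\otimes\vartheta$ is $\Per_n(z)\Gamma(S_n,z)\cL(S_n,z)$, multiplied by the value of a unit of $\Lambda[1/p]$.
\end{prop}
\begin{proof}
Write $\mathcal R(M)=\epsilon(M^{\mathrm{DP}})\Omega_p(M)/\Omega_\infty(M)$. This is the quotient of two determinants, one formed with the Hodge--Tate comparison and one with the complex comparison. By \cite[\S3.2]{Fu}, $\mathcal R(V_x\otimes\vartheta)=u(x)\varpi_{\sgn z}(2\pi i)^{-j}$ with $u\in\I^\times$. For an Artin motive of rank one twisted by $\Q(r)$, the two comparison maps have quotient $(2\pi i)^{-r}$.

For $V_x$, let $\Omega^\pm$ be the complex periods and $\Omega^0$ the Hodge--Tate period of the unramified line. Let $\Delta_\infty$ and $\Delta_p$ be the determinants of the two comparison maps. We have just seen that $\Omega^0/\Omega^\pm=u\varpi_\pm$ and $\Delta_p/\Delta_\infty=(2\pi i)^w$.

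Let $d=\dim M^{\mathrm{DP}}$. For $\Sym^nV_x$ the $p$-adic determinant is $\prod_{i<d}(\Omega^0)^{n-2i}\Delta_p^i$. By \cite[Prop.~7.7]{De}, the complex one is a rational constant times $\Delta_\infty^{d(d-1)/2}$ times the monomial $\Per_n$ evaluated at $\Omega^\pm$. This monomial has degree $\sum_{i<d}(n-2i)$. The twist by $\delta^{-\lfloor n/2\rfloor}\vartheta$ contributes $(2\pi i)^{-d(j+\lfloor n/2\rfloor w)}$. The resulting power of $2\pi i$, together with the factorials, is $\Gamma(S_n,z)$.
\end{proof}

\subsection{Comparison with the CM family}

In this section $\eta$ is generic. Put
\[ R(A)=\frac{\cL(A)}{\cL(A')},\qquad Q(\rho)=\frac{\cE(\rho)}{\cE(\rho')},\qquad c_\pm=\frac{\Omega^w}{\varpi_\pm},\qquad c=c_+c_-. \]
If $\rho=\rho'$ we use the same eigenclass for both, so that $Q(\rho)=1$. Apply Theorem~\ref{thm:interp} and Lemma~\ref{lem:sim} to the given families and to their primed versions. The factor $\kappa$ cancels, and we obtain
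\begin{equation}\label{eq:RQ}
R(\rho\otimes\sigma)^{-1}\sim Q(\rho)Q(\sigma),\qquad R(A_m)^{-1}\sim Q(S_m|_K).
\end{equation}
Since $(\sigma')'=\sigma'$, the first relation gives a form of Chen's cross-ratio formula in families:
\begin{equation}\label{eq:cross}
R(\rho\otimes\sigma)\sim R(\rho\otimes\sigma')\,R(\rho'\otimes\sigma).
\end{equation}
Summands of $\rho$ or $\sigma$ that do not involve $V$ contribute equally to the two sides. So \eqref{eq:cross} also holds for the representations that remain when these summands are removed.

\begin{prop}\label{prop:R}
Let $\nu(a,b)=\max(1-a,0)\cdot\max(b,0)$. Then:
\begin{enumerate}
\item $R(B^1_{a,b})\sim c^{\nu(a,b)}$;
\item $R(S_{2m+1})\sim c^{m(m+1)/2}\,c_{(-1)^m\sgn z}^{m+1}$;
\item $R(S_{2m})\sim c^{m(m+1)/2}$ on the points of sign $(-1)^m$.
\end{enumerate}
\end{prop}
\begin{proof}
By Theorem~\ref{thm:known} we have $R(V)\sim c_{\sgn z}$.

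(a) There is nothing to prove if $a=b$. For $(a,b)=(0,1)$ use $\Ind B^1_{0,1}=V\oplus(V\otimes\omega)$. Next let $b=a+1$ with $a\neq0$. By \eqref{eq:CG} we may assume $a\ge1$. Consider the regular families over $\Q$
\[ \sigma=V\oplus\bigoplus_{i=2}^a\Ind B^1_{i,i},\qquad\rho_r=S_0\oplus\bigoplus_{i=1}^r\Ind B^0_{i,i}, \]
of ranks $2a$ and $2r+1$. We can apply \eqref{eq:RQ} both to $(\sigma,\rho_{a-1})$ and to $(\rho_a,\sigma)$, and the sign \eqref{eq:sign} is the same in the two cases. Hence
\[ R(\sigma\otimes\rho_{a-1})\sim Q(\sigma)^{-1}\sim R(\sigma\otimes\rho_a). \]
The quotient of the outer terms is $R(B^1_{a,a+1})$. So $R(B^1_{a,a+1})\sim1$, as claimed.

Now let $a<b$. By adding characters $B^e_{i,i}$, complete $B^0_{a,b}$ and $B^1_{0,1}$ to regular families over $K$ of ranks $2r+1$ and $2r$, with $r$ large. Then \eqref{eq:cross} and \eqref{eq:CG} give
\[ R(B^1_{a,b+1})\,R(B^1_{a+1,b})\sim R(B^1_{a,b})\,R(B^1_{a+1,b+1})\prod_{i=a}^bR(B^1_{i,i+1}). \]
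The last product is $\sim c$ if $a\le0\le b$, and $\sim1$ otherwise. Accordingly,
\[ \nu(a,b+1)+\nu(a+1,b)-\nu(a,b)-\nu(a+1,b+1) \]
is $1$ or $0$. Induction on $b-a$ finishes the proof of (a).

(b) Let $m\ge1$ and $\varepsilon=(-1)^m\sgn z$. Apply \eqref{eq:cross} over $\Q$ to $S_{2m}$ and to the family $\sigma$ above with $a=m$. This gives
\[ R(S_{2m+1})\,R(S_{2m-1})\sim R(S_{2m}\otimes V')\,R(S'_{2m}\otimes V). \]
We have $S_{2m}\otimes V'=\Ind B^1_{-m,m}$ and $S'_{2m}\otimes V=(V\otimes\omega^m)\oplus\bigoplus_{i=1}^m\Ind B^1_{i,i+1}$. By (a) the right side is $\sim c^{m(m+1)}c_\varepsilon$. By induction $R(S_{2m-1})\sim c^{m(m-1)/2}c_{-\varepsilon}^m$, and the claim follows.

(c) Let $\sigma$ be the regular family $S'_{m-1}|_K$. Then $S_m|_K\otimes\sigma=\bigoplus_{i=1}^mB^1_{i-m,i}$. By \eqref{eq:RQ} and (a),
\[ R(A_m)\sim Q(S_m|_K)^{-1}\sim\prod_{i=1}^mc^{i(m+1-i)}=c^{m(m+1)(m+2)/6}. \]
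Divide this by the same relation for $m-1$ and $\eta\omega$, and use \eqref{eq:Am}.
\end{proof}

\begin{cor}\label{cor:generic}
For generic $\eta$ we have $\Per_n\Gamma(S_n)\cL(S_n)\sim1$ on the critical points in $Z$. Moreover $\cN\cL(B^1_{a,b})\sim1$ for a nowhere vanishing function $\cN$ of $(x,j)$ that does not depend on $\eta$.
\end{cor}
\begin{proof}
By \eqref{eq:CG} and Theorem~\ref{thm:known}, we have $\Omega^{Dw}\Gamma(S_n)\cL(S_n')\sim1$, with $D=m(m+1)$ for $n=2m$ and $D=(m+1)^2$ for $n=2m+1$. This is the degree of $\Per_n$, so Proposition~\ref{prop:R} says $R(S_n)\sim\Omega^{Dw}/\Per_n$. The second claim follows in the same way.
\end{proof}

The error terms do not depend on $\eta$ or $\chi$, except through the sign. This allows us to remove the auxiliary prime and the exceptional characters at the same time.

\begin{prop}\label{prop:remove}
In Situation~\ref{sit} let the $\pi(\rho_x)$ be cuspidal and let $\eta$ be arbitrary. Let $\ell\ne p$ be an odd prime, split in $K$, at which all data are unramified, and let $\eta_\ell$ have order $\ell$ and conductor $\ell^2$. Let $\cN$ be a nowhere vanishing function of $(x,j,\sgn z)$. Assume that $\cN\cL(A)\sim1$ holds for $\eta\eta_\ell$, with the large set $\X^\circ$.

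Then on each component the function $\kappa\,\cE(\rho)\cE(\sigma)/\cN$ is given, at all points of $Z$ above $\X^\circ$, by an element of $\Frac\tilde\I$ without zeros or poles in $\X^\circ$. Consequently the conclusions of Theorem~\ref{thm:interp} hold for $\eta$ above $\X^\circ$, with $\cN$ in place of $\kappa\,\cE(\rho)\cE(\sigma)$ and with an $\cM\in\Frac\tilde\I\otimes_{\tilde\I}\Lambda$ that has no pole in $\X^\circ$.
\end{prop}
\begin{proof}
Call this function $g$. It is the same for $\eta$ and $\eta\eta_\ell$, because $\eta_\ell$ is even, and it vanishes nowhere. Divide \eqref{eq:interp}, in case (i) for $\eta\eta_\ell$, by the assumed relation. We obtain $u\in\cK$ that agrees with $g$ at almost all points above each $x\in\X^\circ$.

A component of $\Lambda$ has the form $\tilde\I[[T]]$. On it, $g$ does not depend on $\chi$. So the restriction of $u$ to the fibre above $x$ takes one value infinitely often, and is therefore constant. Hence $\partial u/\partial T$ vanishes on infinitely many fibres, so it is zero and $u\in\Frac\tilde\I$. Every $j$ occurs in the component with infinitely many $\chi$, so $g(z)=u(x)$ for all $z$. Now divide \eqref{eq:interp}, in case (ii) for $\eta$, by $u$.
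\end{proof}

\subsection{$p$-adic $L$-functions}

\begin{thm}\label{thm:main}
Let $F$ be a new Hida family without complex multiplication, $n\ge1$, and $\eta$ a Dirichlet character of conductor prime to $p$. There are a unique $L_p(S_n,\eta)\in\cK$ and a subset $\X^\circ\subseteq\X$, containing all points of $\X$ of weight at least $3$ and almost all of weight $2$, such that
\begin{equation}\label{eq:main}
L_p(S_n,\eta)(z)=\Per_n(z)\,\Gamma(S_n,z)\,\cL(S_n,z)
\end{equation}
in the following sense.
\begin{enumerate}
\item If $n$ is odd, then $L_p(S_n,\eta)$ lies in $\Frac\tilde\I\otimes_{\tilde\I}\Lambda$ and has no pole in $\X^\circ$. Formula \eqref{eq:main} holds at every critical point above $\X^\circ$.
\item If $n$ is even, then $L_p(S_n,\eta)$ is regular and satisfies \eqref{eq:main} at every critical point above $\X^\circ$ at which $\LF_p\ne0$.
\end{enumerate}
\end{thm}
\begin{proof}
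Uniqueness follows from Zariski density.

(a) Let $n=2m+1$. Choose characters $\eta_1,\eta_2$ as in Proposition~\ref{prop:remove}, at two different primes. For a character $\chi_0$ of $p$-power order and conductor put
\[ \sigma=S_0\oplus\bigoplus_{i=1}^m\Ind B^0_{i,i}\otimes\eta_1\chi_0. \]
Then $S_n\otimes\sigma=S_n\oplus(C\otimes\eta_1\chi_0)$, where $C$ is a sum of representations $\Ind B^1_{a,b}$. Corollary~\ref{cor:generic} applies to $S_n$ with $\eta\eta_2$, and to $C$ with $\eta\eta_1$ and with $\eta\eta_1\eta_2$. Let $\X^\circ$ be a large set that serves for all three. Let $u_C\in\cK$ interpolate the normalized values of $C$ with $\eta\eta_1$. Twisting by $\chi_0$ only translates these functions along the fibres, so the same $\X^\circ$ serves for every $\chi_0$. Denote the translate of $u_C$ by $u_C^{\chi_0}$.

Proposition~\ref{prop:remove}, applied to $(S_n,\sigma)$ with $\eta_\ell=\eta_2$, gives an element $\cM_{\chi_0}$. Put
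\[ L_p=L_p(S_n,\eta)=\frac{\cM_{\chi_0}}{\Eul_\Sigma(S_n\otimes\sigma)\,u_C^{\chi_0}}. \]
It is regular and satisfies \eqref{eq:main} at almost all points above each $x\in\X^\circ$. In particular it does not depend on $\chi_0$.

Fix $x\in\X^\circ$. By the last assertion of Theorem~\ref{thm:interp}, the restriction of $L_p\,u_C^{\chi_0}$ to the fibre is a bounded measure, and it has the expected value at every point of $Z$. On this fibre $u_C$ has only finitely many zeros, poles and points where its interpolation formula fails. Given any point of the fibre, choose $\chi_0$ so that its translate avoids these. It follows that the restriction of $L_p$ has no pole, and that it satisfies \eqref{eq:main} at all critical points.

It remains to show that no component $\Delta$ of the polar divisor of $L_p$ dominates $\operatorname{Spec}\tilde\I$. Such a $\Delta$ has infinitely many translates, since otherwise it would contain a component of a fibre. So we can choose $\chi_0$ such that $u_C^{\chi_0}$ is a unit along $\Delta$. Then $\Delta$ lies in the zero locus of $\Eul_\Sigma$. It is therefore finite over $\operatorname{Spec}\tilde\I$ and meets every fibre. For almost all $x\in\X^\circ$ it does so away from the zero divisor of $L_p$. The restriction of $L_p$ to such a fibre has a pole, which is a contradiction. As $\Lambda$ is normal, this proves (a).

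(b) Let $n=2m$, and consider first the components of sign $(-1)^m$. Put $\cN=\prod_{i\le m}\Per_{2i}\Gamma(S_{2i})$. By Corollary~\ref{cor:generic} and \eqref{eq:Am}, we can apply Proposition~\ref{prop:remove} to $\rho=S_m|_K$. The factor $\Eul_\Sigma(A_m)$ has no zero in $Z$, because $A_m$ has weight $0$ and $j\ge1$. So there is $u_{m,\eta}\in\cK$ that is regular with value $\cN\cL(A_m)$ at all points of $Z$ of this sign above a large set. For $m=0$ this is Theorem~\ref{thm:known}(c). Define
\[ L_p(S_{2m},\eta)=u_{m,\eta}/u_{m-1,\eta\omega}. \]
The complex $L$-values in the denominator are nonzero, since $j\ge1$. As $p$ splits in $K$, every character of $A_{m-1}\otimes\omega$ at $p$ is also a character of $S_{2m}$, with the same slot. By \eqref{eq:LF}, the denominator is therefore nonzero wherever $\LF_p\neq0$ for $S_{2m}$. This proves \eqref{eq:main} on these components.

The other components are exchanged with those for $\eta^{-1}$ by the involution $z\mapsto z^*$ given by $\vartheta\mapsto\vartheta^{-1}|\cdot|$. It preserves the condition $\LF_p\neq0$. We use the functional equation of the self-dual representation $S_{2m}$ to compare the right sides of \eqref{eq:main} at $z$ and at $z^*$. Their quotient is a constant, times the $\epsilon$-factors at the primes $v\neq p$, times two signs for each character $\xi$ of slot $a\ge0$. The archimedean factor contributes $(-1)^{aw-j}$. The identity $\gamma(s,\nu)\gamma(1-s,\nu^{-1})=\nu(-1)$ contributes $\xi_x\vartheta_p(-1)$. The product of these two signs is the value at $-1$ of a $\Lambda^\times$-valued character, so it is constant on components. Thus the quotient is a unit of $\Lambda[1/p]$, and we transport the function already constructed.
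\end{proof}

\begin{rem}
Since $\eta$ is arbitrary and twisting by $\delta$ permutes the points, the theorem applies equally to $\Sym^nV$. The right side of \eqref{eq:main} involves neither $K$ nor $\mu$. By uniqueness and Galois descent, $L_p(S_n,\eta)$ is therefore defined over the original $\tilde\I$ after a finite extension of constants. The condition $\LF_p\neq0$ in (b) is part of the conjecture of Fukaya and Kato, which also asks only for an element of the total ring of fractions \cite[\S3.1]{Fu}.
\end{rem}

\begin{rem}\label{rem:limits}
Three questions are left open. First, we do not bound the denominator in $\I$. Our argument divides by $p$-adic $L$-functions and uses Eisenstein classes whose congruences we do not control. Second, for even $n$ we have not excluded poles in the cyclotomic direction outside the points in (b). Third, the finite set of excluded points of weight $2$ is not effective, so the theorem says nothing about one given elliptic curve. In weight $2$ the only critical value of $B^1_{a,b}$ is the central one, and we know that its cyclotomic twists are generically nonzero only for almost all members of the family.
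\end{rem}

\end{document}
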